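\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Sen}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title{On non-expandable points of smooth groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated group of $C^{2+\alpha}$ circle diffeomorphisms which acts minimally and preserves no probability measure has property $(\star)$ of Deroin, Kleptsyn and Navas: its non-expandable points are parabolic fixed points. There are finitely many of them, and outside their orbits every point can be expanded to a definite scale with bounded distortion.
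\end{abstract}

\section{Introduction}

In this paper we show that the only obstruction to expansion for a smooth minimal group action on the circle is a finite set of parabolic points. More precisely, let $G$ be a finitely generated group of $C^{2+\alpha}$ circle diffeomorphisms, with dense orbits and without an invariant probability measure. A point is non-expandable if no element of $G$ has derivative greater than $1$ there. Our main theorem says that such a point is, on each of its two sides, an isolated fixed point of some element of $G$.

This conclusion is known as property $(\star)$. Deroin, Kleptsyn and Navas \cite{DKN2} introduced it, showed that it implies ergodicity and finiteness of the set of non-expandable points, and asked whether it always holds. The answer is known to be positive for groups of real-analytic diffeomorphisms which are virtually free \cite{DKN3}, or have infinitely many ends \cite{A}, or are one-ended and finitely presented with bounded torsion \cite{FK}. In the smooth category $(\star)$ was verified in \cite{DKN2} for the Ghys--Sergiescu actions \cite{GS} of Thompson's group $T$, and Czudek \cite{C} has recently proved ergodicity for all minimal $C^2$ actions of $T$. Our theorem needs neither analyticity nor any algebraic assumption besides finite generation. In particular an element may be the identity on an interval, or infinitely tangent to the identity at a point. The question was asked in class $C^2$, and also for exceptional minimal sets. Those two cases are not treated here.

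We also obtain an analogue of the Beardon--Maskit theorem \cite{BM} that the limit points of a finitely generated Fuchsian group are conical or parabolic. For a single one-dimensional map, the corresponding statement is Ma\~n\'e's hyperbolicity theorem \cite{M}. The proof imitates the horoballs at the cusps of a Fuchsian group, and measures their distances by Penner's $\lambda$-lengths \cite{P}. Its main tool is cross-ratio distortion (see \cite{dMvS}) along shortest words. We also use the summation argument of Schwartz and Sacksteder \cite{Sc,Sa}, and Hector's way of producing elements in a stabilizer (see \cite{N}).

\section{Setting and statement of the results}

We identify $\Sen$ with $\R/\Z$ and write $U(z,r)=(z-r,z+r)$. By an \emph{interval} we mean a non-empty open arc with two distinct endpoints. For a diffeomorphism $g$ we write $Dg$ for the derivative and $\N g=D^2g/Dg$ for the nonlinearity, so that
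$$\N(g\circ h)=\N h+(\N g\circ h)\,Dh .$$

Fix $0<\alpha\le1$. Denote by $\G^{2+\alpha}$ the class of groups $G$ of orientation preserving diffeomorphisms of $\Sen$ such that:
\begin{itemize}
\item $G$ is finitely generated, and its elements have $\alpha$-H\"older second derivative;
\item every orbit of $G$ is dense;
\item $G$ preserves no probability measure on $\Sen$.
\end{itemize}
The last condition only excludes groups topologically conjugate to groups of rotations. The set of \emph{non-expandable points} is
$$\NE(G)=\{x\in\Sen : Dg(x)\le1\text{ for all }g\in G\}.$$
Our main result is the following.

\begin{teor}\label{star}
Every $G\in\G^{2+\alpha}$ has property $(\star)$. That is, for each $x\in\NE(G)$ there are $g_+,g_-\in G$ fixing $x$, and $d>0$, such that $g_+$ has no fixed point in $(x,x+d)$ and $g_-$ has no fixed point in $(x-d,x)$.
\end{teor}

Note that $Dg_\pm(x)=1$, since $x$ is non-expandable. Define the \emph{weight} of a point by
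$$w(x)=\inf_{g\in G}\frac1{Dg(x)}\in[0,1],$$
and put $B=\{x:w(x)>0\}$. Then $\NE(G)=\{x:w(x)=1\}$, and the chain rule gives
\begin{equation}\label{equiv}
w(g(x))=Dg(x)\,w(x)\qquad\text{for all }g\in G .
\end{equation}
Thus $B$ is invariant, so it is either empty or dense.

Call $x$ \emph{conical} if there are constants $r,M>0$, elements $H_n\in G$ and points $z_n$ such that $H_n(z_n)=x$, $DH_n(z_n)\to0$, and $|\N H_n|\le M$ on $U(z_n,r)$. Conical points have weight zero.

\begin{teor}\label{geom}
For every $G\in\G^{2+\alpha}$ the set $\NE(G)$ is finite, and $B$ is the union of the orbits of its points. Every point outside $B$ is conical, with constants $r$ and $M$ which depend only on $G$.
\end{teor}

Either theorem implies the following (for the first, see \cite{DKN2}).

\begin{cor}\label{erg}
Every $G\in\G^{2+\alpha}$ is ergodic with respect to Lebesgue measure.
\end{cor}

In Section~\ref{sec:stab} we deduce these results from Proposition~\ref{main}, which is then proved in Section~\ref{sec:prop}.

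\section{Conical points and parabolic points}\label{sec:stab}

From now on we fix $G\in\G^{2+\alpha}$, a finite symmetric generating set $S$, and $L\ge2$ such that $L^{-1}\le Ds\le L$ for all $s\in S$.

The only result we take from the literature is the following version of Sacksteder's theorem \cite[Th\'eor\`emes E and F]{DKN1}: \emph{a group of $C^1$ circle diffeomorphisms which preserves no probability measure contains an element with a hyperbolic fixed point.} So we may fix $f\in G$ and $p$ with $f(p)=p$ and $\mu:=Df(p)<1$. Since $f$ is $C^2$, there is a small $\sigma>0$ such that $U_0=U(p,\sigma)$ satisfies
\begin{equation}\label{hyp}
f(U_0)\subset U_0,\qquad \mu^k/2\le Df^k\le2\mu^k\ \text{ on }U_0\text{ for all }k\ge0 .
\end{equation}
The orbit of $p$ is disjoint from $B$. Every interval has an image under $G$ which contains $p$, hence also an image which contains $U_0$. In particular
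\begin{equation}\label{expansive}
\text{every interval has an image under $G$ of length greater than }\sigma .
\end{equation}

We say that $x$ is \emph{$M$-good} if there are $h\in G$ and $z\in\Sen$ with
$$h(z)=x,\qquad Dh(z)\le1/2,\qquad |\N h|\le M\ \text{ on }U(z,1/M).$$

\begin{prop}\label{main}
Suppose $B\ne\emptyset$. Then:
\begin{enumerate}
\item[(a)] There is $\lambda_0>0$ such that $\dist(x,y)\ge\lambda_0\sqrt{w(x)w(y)}$ for all $x\ne y$.
\item[(b)] There is $\eps_0\in(0,1/2)$ such that, if $g\in G$ fixes both endpoints of an interval $J$ and $|Dg-1|\le\eps_0$ on $J$, then $g$ is the identity on $J$.
\item[(c)] There is $M>0$ such that all but finitely many points of $\Sen$ are $M$-good.
\end{enumerate}
\end{prop}

By (a), the set $\{w\ge\eta\}$ is finite for every $\eta>0$. In particular $\NE(G)$ is finite. We now derive the theorems from the proposition.

\subsection{Proof of Theorem~\ref{geom}}\label{sec:geom}

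There are $\theta<1$ and $M_0>0$ such that for every $x\notin\NE(G)$ we can find $h\in G$ and $z$ with
\begin{equation}\label{step}
h(z)=x,\qquad Dh(z)\le\theta^2,\qquad|\N h|\le M_0\ \text{ on }U(z,1/M_0).
\end{equation}
If $B=\emptyset$ this follows from compactness of $\Sen$. Otherwise it follows from Proposition~\ref{main}~(c), after adjusting the constants to take care of the finitely many points outside $\NE(G)$ which are not $M$-good.

Put $M_1=M_0/(1-\theta)$, and choose $0<r\le\min(1/4,1/M_0)$ with $e^{M_0r}\theta\le1$ and $M_1r\le\log2$. A map $h$ as in \eqref{step} has $Dh\le\theta$ on $U(z,r)$, so it sends $U(z,r)$ into $U(x,r)$.

Given $x\in\Sen$, we define its \emph{expansion sequence} as follows. Let $z_0=x$ and $H_0=\id$. If $z_n\in\NE(G)$, the sequence stops. Otherwise apply \eqref{step} to $z_n$ to get $h_{n+1}$ and $z_{n+1}$ with $h_{n+1}(z_{n+1})=z_n$, and set $H_{n+1}=H_n\circ h_{n+1}$. By the chain rule $H_n(z_n)=x$, $DH_n(z_n)\le\theta^n$, and
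\begin{equation}\label{Hn}
|\N H_n|\le M_1,\qquad\frac12\le\frac{DH_n}{DH_n(z_n)}\le2\qquad\text{on }U(z_n,r).
\end{equation}
If the sequence never stops, then $x$ is conical with constants $r$ and $M_1$, so $x\notin B$. If it stops at step $n$, then $x$ lies in the orbit of $z_n\in\NE(G)$, and $w(x)=DH_n(z_n)>0$. This proves Theorem~\ref{geom}.\qed

\begin{proof}[Proof of Corollary~\ref{erg}]
Let $X$ be an invariant set of positive measure. As $B$ is countable, $X$ has a density point $x\notin B$. By \eqref{Hn}, the proportion of $X$ in $U(z_n,r)$ tends to $1$. So $X$ has full measure in $U(z,r)$ for any limit point $z$ of $(z_n)$. Finitely many images of this interval cover $\Sen$.
\end{proof}

\subsection{Proof of Theorem~\ref{star}}

Let $x_0\in\NE(G)$ and let $O$ be its orbit. We construct $g_+$, the construction of $g_-$ being symmetric.

\medskip
\emph{Step 1. Generators of the stabilizer.} For $v\in O$, the expansion sequence of $v$ stops at a point $z_n$ of the finite set $O\cap\NE(G)$. For each point $z$ of this set fix $k_z\in G$ with $k_z(x_0)=z$, taking $k_{x_0}=\id$, and put $h_v=H_n\circ k_{z_n}$. Then $h_v(x_0)=v$ and $h_{x_0}=\id$. By \eqref{equiv} and \eqref{Hn}, there are $r_1,M_2>0$ independent of $v$ such that
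\begin{equation}\label{hv}
|\N h_v|\le M_2,\qquad w(v)/2\le Dh_v\le2w(v)\qquad\text{on }U(x_0,r_1).
\end{equation}
Consider the set
$$\Gamma=\{h_{s(v)}^{-1}\circ s\circ h_v : s\in S,\ v\in O\}.$$
Its elements fix $x_0$ with derivative $1$. By induction on word length, every $g\in G$ equals $h_{g(x_0)}\circ\gamma_k\circ\dots\circ\gamma_1$ for some $\gamma_i\in\Gamma$.

Let $r_2=r_1/(4L^2)$ and $\gamma=h_{s(v)}^{-1}\circ s\circ h_v$. Since $w(s(v))\ge w(v)/L$, it follows from \eqref{hv} that $\gamma$ maps $U(x_0,r_2)$ into $U(x_0,r_1)$ with $D\gamma\le4L^2$. Hence
$$\N\gamma=\N(s\circ h_v)-(\N h_{s(v)}\circ\gamma)\,D\gamma$$
is bounded on $U(x_0,r_2)$, uniformly in $\gamma\in\Gamma$.

As $B$ is dense, there is $w_0>0$ such that every interval of length $r$ contains a point of weight at least $w_0$. Choose $0<\eps\le\eps_0$ with $8\eps r<\lambda_0w_0$. Then choose $0<d<\min(r_2,\sigma/2)$ such that
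$$|D\gamma-1|\le\eps\quad\text{on }[x_0,x_0+d]\text{ for all }\gamma\in\Gamma .$$

\medskip
\emph{Step 2. There is no common fixed point.} Let $e_\gamma$ be the largest fixed point of $\gamma\in\Gamma$ in $[x_0,x_0+d]$. By Proposition~\ref{main}~(b), $\gamma$ is the identity on $[x_0,e_\gamma]$. Suppose that $y=\inf_\gamma e_\gamma>x_0$. Then every $g\in G$ agrees on $(x_0,y)$ with some $h_v$. By \eqref{hv} all images of $(x_0,y)$ have length at most $2d<\sigma$, contradicting \eqref{expansive}. Therefore $\inf_\gamma e_\gamma=x_0$.

\medskip
\emph{Step 3. The infimum is attained.} Let $e=e_\gamma\le x_0+d/2$. We claim that $w(e)>d/4$.

For $t\in(e,x_0+d)$ we have $0<|\gamma(t)-t|\le\eps(t-e)$ and $w(\gamma(t))\ge w(t)/2$. So Proposition~\ref{main}~(a) gives
\begin{equation}\label{thin}
w(t)\le\frac{2\eps}{\lambda_0}(t-e)<\frac{w_0}{4r}(t-e).
\end{equation}
Let $(H_n,z_n)$ be the expansion sequence of $e$, and suppose that $DH_n(z_n)\le d/4$ for some $n$. Take $t_0\in(z_n,z_n+r)$ with $w(t_0)\ge w_0$, and put $t=H_n(t_0)$. By \eqref{Hn},
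$$0<t-e\le2r\,DH_n(z_n)<d/2,\qquad w(t)\ge w_0\,DH_n(z_n)/2 ,$$
which contradicts \eqref{thin}. Thus $DH_n(z_n)>d/4$ for all $n$. Hence the sequence stops, and $w(e)>d/4$ as claimed.

Only finitely many points have weight greater than $d/4$. So by Step~2 there is $\gamma\in\Gamma$ with $e_\gamma=x_0$, and we take $g_+=\gamma$.\qed

\section{Geometric properties of minimal actions}\label{sec:prop}

It remains to prove Proposition~\ref{main}. Throughout this section $B\ne\emptyset$.

\subsection{Distortion along words}

We compute on an interval by lifting it to $\R$. For $I=(a,b)$ put
$$\rho_I(y)=\frac{(y-a)(b-y)}{b-a}.$$
The \emph{hyperbolic metric} of $I$ is $dy/\rho_I(y)$. We have
$$\tfrac12\dist(y,\partial I)\le\rho_I(y)\le\dist(y,\partial I),\qquad\rho_I\le|I|/4,\qquad|D\rho_I|\le1 .$$
The last inequality says that $\log\rho_I$ is $1$-Lipschitz for the hyperbolic metric.

An \emph{edge} is an interval $I=(a,b)$ with $a,b\in B$. For an edge we define
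$$\lambda(I)=\frac{|I|}{\sqrt{w(a)w(b)}}\ge|I|,\qquad u_I(y)=\log\frac{y-a}{b-y}+\frac12\log\frac{w(b)}{w(a)} .$$
The function $u_I$ is an isometry from the hyperbolic metric of $I$ onto $\R$. The group $G$ permutes the edges.

A \emph{word} is a composition $g=s_n\circ\dots\circ s_1$ with specified letters $s_j\in S$, where $n\ge0$. Given a word, an interval $I$ and $y\in I$, we write $g_j=s_j\circ\dots\circ s_1$, $I_j=g_j(I)$ and $y_j=g_j(y)$.

\begin{lemma}\label{dist}
There is $A>0$ with the following property. For a word $g$ of length $n$, an interval $I$ and $y\in I$, put
$$\tau(y)=A\sum_{j=0}^{n-1}|I_j|^\alpha\rho_{I_j}(y_j),\qquad K=A\sum_{j=0}^{n-1}|I_j|^{1+\alpha}\ge\tau(y).$$
Then
\begin{enumerate}
\item[(i)] $\displaystyle\left|\log\frac{Dg(y)\,\rho_I(y)}{\rho_{g(I)}(g(y))}\right|\le\tau(y)$;
\item[(ii)] $\rho_I(y)\,|\N g(y)|\le(\tau(y)+2)\,e^{\tau(y)}$;
\item[(iii)] if $I$ is an edge, then $|\log\lambda(g(I))-\log\lambda(I)|\le K$ and $|u_{g(I)}\circ g-u_I|\le K$.
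\end{enumerate}
\end{lemma}

We call $K$ the \emph{cost} of the word on $I$.

\begin{proof}
For a lift of $s\in S$ let
$$\Delta(x,y)=\log\frac{s(x)-s(y)}{x-y}=\log\int_0^1Ds(y+t(x-y))\,dt .$$
This function is symmetric, and its partial derivative $\partial_1\Delta$ is uniformly $\alpha$-H\"older on $\{|x-y|\le1\}$. Write $I=(a,b)$, and let $P_g(y)$ be the logarithm in (i). For the single letter $s$,
$$P_s(y)=\Delta(y,y)+\Delta(a,b)-\Delta(y,a)-\Delta(y,b).$$
This vanishes at $a$ and $b$, and its derivative is
$$2\partial_1\Delta(y,y)-\partial_1\Delta(y,a)-\partial_1\Delta(y,b)=O(|I|^\alpha).$$
So for large $A$ we have $|DP_s|\le A|I|^\alpha$ and $|P_s|\le A|I|^\alpha\rho_I$.

For a word, $P_g=\sum_{j<n}P_{s_{j+1}}\circ g_j$, where the $j$-th term is taken on $I_j$. This gives (i). Applying (i) to $g_j$ we get $\rho_I(y)Dg_j(y)\le e^{\tau(y)}\rho_{I_j}(y_j)$, and hence $\rho_I|DP_g|\le\tau e^\tau$. Now (ii) follows from
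$$\N g=DP_g-\frac{D\rho_I}{\rho_I}+\Big(\frac{D\rho_{g(I)}}{\rho_{g(I)}}\circ g\Big)Dg .$$

For $y,y'\in[a,b]$ put
$$T(y,y')=\Delta(a,y)-\Delta(b,y)-\Delta(a,y')+\Delta(b,y').$$
Integrating $\partial_1\Delta(\cdot,y')-\partial_1\Delta(\cdot,y)$ over $I$ shows that $T=O(|I|^{1+\alpha})$. By \eqref{equiv},
$$\log\frac{\lambda(s(I))}{\lambda(I)}=-\frac{T(a,b)}2,\qquad u_{s(I)}(s(y))-u_I(y)=\frac{T(y,a)+T(y,b)}2 .$$
Summing over the letters gives (iii).
\end{proof}

\subsection{Proof of Proposition~\ref{main} (a)}

We must show that $\lambda$ is bounded below on the set of all edges.

We first treat edges $I$ containing $p$. If $I\not\subset U_0$, then $\lambda(I)\ge|I|\ge\sigma$. Otherwise let $k$ be maximal with $I'=f^{-k}(I)\subset U_0$. Then $|I'|\ge\sigma\min Df$, and $\lambda(I)\ge\lambda(I')/4\ge|I'|/4$ by \eqref{hyp}. So there is $\eta_0>0$ such that $\lambda(I)\ge\eta_0$ whenever $p\in I$.

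Let $\eta<\min(\eta_0/2,1/100)$, and suppose that the union $V$ of all edges with $\lambda<\eta$ is not empty. The orbit of $p$ meets $V$. Among all pairs consisting of an edge $I$ with $\lambda(I)<\eta$ and a word $g$ with $p\in g(I)$, choose one for which the length $n$ of $g$ is minimal. Let $y=g^{-1}(p)$ and $I_j=(a_j,b_j)$. By minimality of $n$,
\begin{equation}\label{short}
y_j\notin V\quad(1\le j\le n),\qquad y_j\notin I_i\quad(0\le i<j\le n).
\end{equation}
Also $y_j\notin B$, so $y_j$ is never an endpoint of an edge. Let $N\le n$ be the first index with $\lambda(I_N)>2\eta$. By Lemma~\ref{dist}~(iii),
\begin{equation}\label{lower}
A\sum_{j=0}^{N-1}|I_j|^{1+\alpha}\ge\log2 .
\end{equation}
We show that the sum is $O(\eta^\alpha)$.

Say that an edge $(a,b)$ has \emph{type} $(k,l)$, where $k,l\ge0$, if
$$2^{-k-1}<w(a)\le2^{-k},\qquad2^{-l-1}<w(b)\le2^{-l}.$$
We count the indices $1\le j<N$ for which $I_j$ has a given type $(k,l)$. We may assume $k\le l$, the other case being symmetric. These edges have length at most
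$$\ell=2\eta\,2^{-(k+l)/2}.$$
Divide $\Sen$ into at most $2^{k+2}/\eta$ arcs of length at most $\eta2^{-k-1}$, and consider only those indices for which $a_j$ lies in one given arc.

For any two such indices we have $a_j<y_i$. Otherwise the edge $(a_i,a_j)$, which has $\lambda<\eta$, would contain $y_i$, against \eqref{short}. If $i<j$, then from $a_i<y_j$ and $y_j\notin I_i$ we get
$$b_i<y_j<b_j .$$
Since $y_j\notin V$, the edge $(b_i,b_j)$ has $\lambda\ge\eta$, so $b_j-b_i>\eta2^{-l-1}$. On the other hand $a_j<y_i<b_i$, so $b_j-b_i\le\ell$. Therefore the given arc accounts for at most
$$1+\frac{\ell}{\eta2^{-l-1}}\le5\cdot2^{(l-k)/2}$$
indices. Altogether at most $20\cdot2^{(k+l)/2}/\eta=40/\ell$ indices have type $(k,l)$, and they contribute at most $40\,\ell^\alpha$ to the sum. Hence
$$\sum_{j=0}^{N-1}|I_j|^{1+\alpha}\le\eta^{1+\alpha}+40(2\eta)^\alpha\sum_{k,l\ge0}2^{-\alpha(k+l)/2}.$$
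For small $\eta$ this contradicts \eqref{lower}, and (a) follows.\qed

\begin{cor}\label{sum}
For every $\Lambda>0$, the sum of $|I|^{1+\alpha}$ over all edges with $\lambda(I)\le\Lambda$ is finite.
\end{cor}

\begin{proof}
Such an edge $(a,b)$ of type $(k,l)$ has length at most $\Lambda2^{-(k+l)/2}$. Say $k\le l$. By (a) there are $O(2^k)$ choices for $a$, and then $O(2^{(l-k)/2})$ choices for $b$. So this type contributes $O(2^{-\alpha(k+l)/2})$.
\end{proof}

\subsection{First entries and the proof of Proposition~\ref{main} (b)}

The images of an interval along a shortest word need not be disjoint. But among images of comparable length, the pieces between the followed point and a suitable endpoint overlap very little. This is enough to bound $\tau$.

\begin{lemma}\label{entry}
There is $\tau_0>0$ such that for every interval $J$, if $g$ is a word of minimal length with $p\in g(J)$, then $\tau(g^{-1}(p))\le\tau_0$.
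\end{lemma}

\begin{proof}
Let $y=g^{-1}(p)$ and $J_j=(a_j,b_j)$. By minimality, $y_j\notin J_i$ for $i<j$.

Fix $k\ge0$. An interval $J_j$ with $2^{-k-1}<|J_j|\le2^{-k}$ contains one of the $2^{k+1}$ points of $2^{-k-1}\Z/\Z$. Consider those which contain a given such point $q$, and lift them so that they contain the same lift of $q$. If $i<j$ are two of their indices and $y_j\ge q$, then $y_j\ge b_i$. So the intervals $(y_j,b_j)$ with $y_j\ge q$ are pairwise disjoint, and they lie in $(q,q+2^{-k})$. In the same way, the intervals $(a_j,y_j)$ with $y_j<q$ are pairwise disjoint and lie in $(q-2^{-k},q)$.

Thus the sum of $\rho_{J_j}(y_j)$ is at most $2^{1-k}$ for each $q$, and at most $4$ for each $k$. We may take $\tau_0=4A\sum_{k\ge0}2^{-k\alpha}$.
\end{proof}

\begin{lemma}\label{marker}
There is $c_1\in(0,1)$ such that every interval $J$ contains the closure of an edge $I=(a,b)$ with
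$$|I|\ge c_1\dist(I,\partial J),\qquad w(a)\ge c_1|I|,\qquad w(b)\ge c_1|I| .$$
\end{lemma}

\begin{proof}
We write $\asymp$ for comparability with constants independent of $J$. Take $g$ as in Lemma~\ref{entry}, and put $y=g^{-1}(p)$ and $R=\rho_{g(J)}(p)\le1/4$. Let $Y\subset J$ be the hyperbolic ball about $y$ of radius $e^{-2\tau_0}/2$.

Suppose that $y'\in Y$ and that $\tau\le2\tau_0$ between $y$ and $y'$. By Lemma~\ref{dist}~(i), the hyperbolic distance from $y_j$ to $y_j'$ in $J_j$ is at most $1/2$ for every $j$. Hence $\rho_{J_j}(y_j')$ and $\rho_{J_j}(y_j)$ differ by a factor of at most $e^{1/2}$, and so $\tau(y')\le e^{1/2}\tau_0<2\tau_0$. By continuity these estimates hold on all of $Y$. Consequently
$$Dg\asymp R/\rho_J(y)\quad\text{on }Y,$$
and $g(Y)\supset U(p,cR)$ for some $c>0$ independent of $J$.

Fix once and for all an edge $I^*$ whose closure lies in $U_0$. By \eqref{hyp}, the edge $f^k(I^*)$ lies in $U(p,2\sigma\mu^k)$, and its length and the weights of its endpoints are $\asymp\mu^k$. Take the least $k\ge0$ with $2\sigma\mu^k<cR$, so that $\mu^k\asymp R$. Then $I=g^{-1}(f^k(I^*))$ has closure in $Y$, and its length and the weights of its endpoints are $\asymp\rho_J(y)$. Finally $\dist(I,\partial J)\le2e^{1/2}\rho_J(y)$.
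\end{proof}

\begin{proof}[Proof of Proposition~\ref{main} (b)]
Suppose that $g$ is not the identity on $J$. Passing to a subinterval, we may assume that $g$ fixes the endpoints of $J$ and no point inside. Take $I=(a,b)$ from Lemma~\ref{marker}. Then
$$0<|g(a)-a|\le\eps_0\dist(a,\partial J)\le2\eps_0c_1^{-2}w(a),\qquad w(g(a))\ge w(a)/2 .$$
This contradicts (a) if $\eps_0<\min(1/2,\,c_1^2\lambda_0/4)$.
\end{proof}

\subsection{Small words and marked edges}

Put $\Lambda=1/c_1$, and fix $0<\kappa<1/2$ with $e^{2\kappa}-1\le\eps_0$. By Corollary~\ref{sum} there is $0<\delta<\sigma$ such that
\begin{equation}\label{delta}
A\sum|I|^{1+\alpha}\le\kappa,
\end{equation}
where the sum runs over all edges with $\lambda(I)\le4\Lambda$ and $|I|\le\delta$. A word of length $n$ is \emph{small on $I$} if $|I_j|\le\delta$ for all $0\le j\le n$.

\begin{lemma}\label{small}
Let $I$ be an edge with $\lambda(I)\le2\Lambda$, let $g$ be a word which is small on $I$, and put $I'=g(I)$. Then $\lambda(I')\le2\lambda(I)$ and $|u_{I'}\circ g-u_I|\le\kappa$. Moreover
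$$\frac12\le\frac{\rho_I\,Dg}{\rho_{I'}\circ g}\le2\ \text{ and }\ \rho_I|\N g|\le5\ \text{ on }I,\qquad\rho_{I'}|\N(g^{-1})|\le5\ \text{ on }I' .$$
\end{lemma}

\begin{proof}
Call a word of length $k$ \emph{reduced} if the edges $I_0,\dots,I_k$ are distinct and all occur in the sum \eqref{delta}. A reduced word has cost at most $\kappa$ on $I$, and so does its inverse on $I_k$. By Lemma~\ref{dist}, it suffices to show that $g$ agrees on $I$ with a reduced word.

By induction on the length, we may assume that $g=s_{k+1}\circ\dots\circ s_1$, where the first $k$ letters form a reduced word. Then the cost of $g$ is at most $\kappa$, so $\lambda(I_{k+1})\le4\Lambda$. If $I_{k+1}$ differs from $I_0,\dots,I_k$, then $g$ is reduced.

Otherwise $I_{k+1}=I_i$ for some $i\le k$. The word $\gamma=s_{k+1}\circ\dots\circ s_{i+1}$ maps $I_i$ onto itself with cost at most $\kappa$. By Lemma~\ref{dist}~(iii) it moves points of $I_i$ by a hyperbolic distance at most $\kappa$. By (i) it follows that $|\log D\gamma|\le2\kappa$ on $I_i$. So $\gamma$ is the identity on $I_i$ by Proposition~\ref{main}~(b), and $g$ agrees on $I$ with the reduced word $g_i$.
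\end{proof}

A \emph{marked edge} is a pair $(I,E)=(g(I^0),g(E^0))$, where $I^0$ is an edge with $\lambda(I^0)\le\Lambda$, where $E^0=\{|u_{I^0}|<1\}$, and where $g$ is a word which is small on $I^0$. By definition, the image of a marked edge $(I,E)$ under a word which is small on $I$ is again a marked edge. By Lemma~\ref{small}, every marked edge satisfies
$$\lambda(I)\le2\Lambda,\qquad\{|u_I|\le1/2\}\subset E\subset\{|u_I|<2\}.$$
If $|I|\ge t$, then the weights of both endpoints lie in $[t^2/(4\Lambda^2),1]$. Hence for each $t>0$ there is $m(t)\in(0,t]$ such that all marked edges satisfy
\begin{equation}\label{margin}
|I|\ge t\quad\Longrightarrow\quad|E|\ge m(t)\ \text{ and }\ \dist(E,\partial I)\ge m(t).
\end{equation}
We fix the constants
$$m_0=m(\delta/L),\qquad\delta_1=\frac{m_0}{4L},\qquad m_1=m(\delta_1/L),\qquad t_1=\frac{m_1^2}{10L},$$
so that $L\delta_1\le\delta$ and $m_1\le m_0$, and we define the open set
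$$\Omega=\bigcup\{E:(I,E)\text{ is a marked edge with }|I|\le\delta_1\}.$$

\begin{lemma}\label{inside}
Every point of $\Omega$ is $(20/m_0)$-good.
\end{lemma}

\begin{proof}
Let $x\in E$, where $(I,E)$ is a marked edge with $|I|\le\delta_1$. By \eqref{expansive}, some word makes $I$ longer than $\delta$. Let $g$ be its longest initial subword which is small on $I$. Then $|g(I)|>\delta/L$, so $z=g(x)$ is at distance at least $m_0$ from $\partial g(I)$. By Lemma~\ref{small}, the map $h=g^{-1}$ satisfies $|\N h|\le20/m_0$ on $U(z,m_0/2)$, and $Dh(z)\le\delta_1/m_0\le1/2$.
\end{proof}

Points outside $\Omega$ will be expanded together with a nearby component of $\Omega$. The components are disjoint, like the gaps of an invariant Cantor set. Although $G$ does not permute them, the next lemma allows us to argue as if it did.

\begin{lemma}\label{gaps}
There is $M_3>0$ with the following property. Let $W$ be a component of $\Omega$, and let $g$ be a word of length $n$ with $|g(W)|>\delta$. Suppose that $W_j$ is a component of $\Omega$ with $|W_j|<t_1$. Then there is $j'$ with $j<j'\le n$ such that $W_{j'}$ is a component of $\Omega$, and $|\N(g_{j'}\circ g_j^{-1})|\le M_3$ on the $t_1$-neighborhood of $W_j$.
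\end{lemma}

\begin{proof}
Put $M_3=\max_{s\in S}\|\N s\|_\infty+20L/m_1$. Call an interval \emph{covered} if it is a union of sets $E$ coming from marked edges $(I,E)$ with $|I|\le\delta_1$. Components of $\Omega$ are covered, and a covered interval whose endpoints lie outside $\Omega$ is a component. If a covered interval has length less than $m_1$, then by \eqref{margin} the edges involved have length less than $\delta_1/L$. So its image under any $s\in S$ is covered.

We have $j<n$, and $W_{j+1}$ is covered. If its endpoints lie outside $\Omega$, we take $j'=j+1$.

Otherwise an endpoint $e$ of $W_{j+1}$ lies in $E$, for a marked edge $(I,E)$ with $|I|\le\delta_1$. The image of $(I,E)$ under $s_{j+1}^{-1}$ is a marked edge, and $s_{j+1}^{-1}(e)\notin\Omega$. So this image is longer than $\delta_1$. It follows that $|I|>\delta_1/L$ and $\dist(e,\partial I)\ge m_1$.

Let $Y$ be the image under $s_{j+1}$ of the $t_1$-neighborhood of $W_j$. Its points are within $2Lt_1\le m_1/2$ of $e$. Hence $W_{j+1}\subset Y\subset I$, and $\rho_I\ge m_1/4$ on $Y$.

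Let $j'\ge j+1$ be maximal such that the word $\psi=s_{j'}\circ\dots\circ s_{j+2}$ is small on $I$. As $|W_n|>\delta$, we have $j'<n$. So $I'=\psi(I)$ is longer than $\delta/L$, and $\dist(\psi(e),\partial I')\ge m_0$. By Lemma~\ref{small}, $|\N\psi|\le20/m_1$ on $Y$, which gives the required bound on the nonlinearity. The same lemma shows that every initial subword of $\psi$ has derivative at most $2/m_1$ on $Y$. Therefore
$$|W_i|\le2Lt_1/m_1=m_1/5\qquad\text{for }j<i\le j',$$
and so $W_{j'}$ is covered.

It remains to show that the endpoints of $W_{j'}$ lie outside $\Omega$. Suppose that one of them lies in $E''$, for a marked edge $(I'',E'')$ with $|I''|\le\delta_1$. All points of $I''$ are within $m_1/5+\delta_1\le m_0/2$ of $\psi(e)$. So $I''\subset I'$, and $\rho_{I'}\ge m_0/4$ on $I''$. The word $\psi^{-1}$ is small on $I'$, hence also on $I''$, and Lemma~\ref{small} gives
$$D\psi^{-1}\le2\,\frac{\delta_1/4}{m_0/4}\le\frac1L\quad\text{on }I'' .$$
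Thus the image of $(I'',E'')$ under $s_{j+1}^{-1}\circ\psi^{-1}$ is a marked edge of length at most $\delta_1$. Its marked part contains an endpoint of $W_j$. This is impossible, because $W_j$ is a component of $\Omega$.
\end{proof}

\subsection{Proof of Proposition~\ref{main} (c)}

\begin{lemma}\label{near}
For every $Q>0$ there is $t>0$ such that, if $W$ is a component of $\Omega$ with $|W|\le t/4$ and $\dist(x,W)\le Q|W|$, then $x$ is $(2/t)$-good.
\end{lemma}

\begin{proof}
Let $\omega(t)$ be the total length of the components of $\Omega$ which are shorter than $t$. Then $\omega(t)\to0$ as $t\to0$. Put $Q'=2(2Q+3)$, and choose $t$ with
$$Q't\le t_1,\qquad Q'M_3\,\omega(t)\le\log2 .$$
By \eqref{expansive}, some word makes $W$ longer than $\delta$. Applying Lemma~\ref{gaps} repeatedly along this word, we obtain components $W=W^0,W^1,\dots,W^k$ of $\Omega$, and elements $\phi_i\in G$ with $\phi_i(W^i)=W^{i+1}$, such that:
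\begin{itemize}
\item $|W^i|<t$ for $i<k$, and $|W^k|\ge t$;
\item $|\N\phi_i|\le M_3$ on the $t_1$-neighborhood of $W^i$.
\end{itemize}
If a component occurs twice, we delete the steps in between. So we may assume that the $W^i$ are distinct, and then $\sum_{i<k}|W^i|\le\omega(t)$.

Let $\widehat W$ be the $(Q+1)|W|$-neighborhood of $W$, and let $\Phi_i=\phi_{i-1}\circ\dots\circ\phi_0$. We claim that $\sup D\Phi_i\le2\inf D\Phi_i$ on $\widehat W$ for all $i\le k$. Suppose this holds for all $i<i_0$. For these $i$ we have $|\Phi_i(\widehat W)|\le Q'|W^i|\le t_1$. So the oscillation of $\log D\Phi_{i_0}$ on $\widehat W$ is at most $Q'M_3\,\omega(t)\le\log2$, and the claim follows by induction.

Consequently $\Phi=\Phi_k$ satisfies, on $\widehat W$,
$$D\Phi\ge\frac{t}{2|W|},\qquad|\N\Phi|\le M_3\sum_{i<k}\frac{2|W^i|}{|W|}\le\frac1{|W|}.$$
Put $z=\Phi(x)$ and $h=\Phi^{-1}$. As $U(x,|W|)\subset\widehat W$, we have $U(z,t/2)\subset\Phi(\widehat W)$. On this interval $|\N h|\le2/t$ and $Dh\le2|W|/t\le1/2$.
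\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{main}]
Let $I=(a,b)$ be an edge as in Lemma~\ref{marker}. Then $\lambda(I)\le\Lambda$. By (a), both $w(a)$ and $w(b)$ lie between $c_1|I|$ and $|I|/(c_1\lambda_0^2)$. So $E=\{|u_I|<1\}$ has length at least $c_2|I|$, where $c_2>0$ depends only on $c_1$ and $\lambda_0$. Put $Q=(1+1/c_1)/c_2$, take $t$ from Lemma~\ref{near}, and let
$$M=\max(20/m_0,\,2/t).$$

Suppose that two points which are not $M$-good bound an interval $J$ of length at most $\min(\delta_1,t/4)$. By Lemma~\ref{inside}, they lie outside $\Omega$. Take $I\subset J$ from Lemma~\ref{marker}, and $E$ as above. Then $(I,E)$ is a marked edge with $|I|\le\delta_1$. So $E$ lies in a component $W$ of $\Omega$, and $W\subset J$. We have $|W|\le t/4$ and
$$\dist(W,\partial J)\le\dist(I,\partial J)+|I|\le(1+1/c_1)|I|\le Q|W| .$$
By Lemma~\ref{near}, an endpoint of $J$ is $M$-good, a contradiction. Thus the points which are not $M$-good are uniformly separated, and there are finitely many of them.
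\end{proof}

\begin{thebibliography}{DKN3}

\bibitem[A]{A} S. Alvarez, D. Filimonov, V. Kleptsyn, D. Malicet, C. Meni\~no Cot\'on, A. Navas \& M. Triestino, Groups with infinitely many ends acting analytically on the circle, \textit{J. Topol.} 12 (2019), 1315--1367.

\bibitem[BM]{BM} A. Beardon \& B. Maskit, Limit points of Kleinian groups and finite sided fundamental polyhedra, \textit{Acta Math.} 132 (1974), 1--12.

\bibitem[C]{C} K. Czudek, Ergodicity of $C^2$ minimal actions of Thompson group $T$ on the circle, arXiv:2605.21761 (2026).

\bibitem[DKN1]{DKN1} B. Deroin, V. Kleptsyn \& A. Navas, Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire, \textit{Acta Math.} 199 (2007), 199--262.

\bibitem[DKN2]{DKN2} B. Deroin, V. Kleptsyn \& A. Navas, On the question of ergodicity for minimal group actions on the circle, \textit{Mosc. Math. J.} 9 (2009), 263--303.

\bibitem[DKN3]{DKN3} B. Deroin, V. Kleptsyn \& A. Navas, On the ergodic theory of free group actions by real-analytic circle diffeomorphisms, \textit{Invent. Math.} 212 (2018), 731--779.

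\bibitem[FK]{FK} D. Filimonov \& V. Kleptsyn, One-end finitely presented groups acting on the circle, \textit{Nonlinearity} 27 (2014), 1205--1223.

\bibitem[GS]{GS} \'E. Ghys \& V. Sergiescu, Sur un groupe remarquable de diff\'eomorphismes du cercle, \textit{Comment. Math. Helv.} 62 (1987), 185--239.

\bibitem[M]{M} R. Ma\~n\'e, Hyperbolicity, sinks and measure in one-dimensional dynamics, \textit{Comm. Math. Phys.} 100 (1985), 495--524.

\bibitem[dMvS]{dMvS} W. de Melo \& S. van Strien, \textit{One-Dimensional Dynamics}, Springer-Verlag (1993).

\bibitem[N]{N} A. Navas, \textit{Groups of Circle Diffeomorphisms}, University of Chicago Press (2011).

\bibitem[P]{P} R. Penner, The decorated Teichm\"uller space of punctured surfaces, \textit{Comm. Math. Phys.} 113 (1987), 299--339.

\bibitem[Sa]{Sa} R. Sacksteder, Foliations and pseudogroups, \textit{Amer. J. Math.} 87 (1965), 79--102.

\bibitem[Sc]{Sc} A. Schwartz, A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds, \textit{Amer. J. Math.} 85 (1963), 453--458.

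\end{thebibliography}
\end{document}
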